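# Purely absolutely continuous spectrum and the Bethe–Sommerfeld property for quasi-periodic Schrödinger operators on $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$, and let $V$ be a quasi-periodic potential on $\mathbb R^d$ generated by any real analytic or Gevrey function on a torus. We prove that, for almost every choice of frequencies and every phase, the spectrum of $-\Delta+V$ contains a half-line and is purely absolutely continuous there. At these energies the Bloch waves are complete and transport is ballistic. For small potentials and most frequencies, the whole spectrum is purely absolutely continuous.

## 1. Introduction

Fix $l>d\ge2$, $0<\gamma\le1$, and coefficients $v_n$, $n\in\mathbb Z^l$, with
$$v_{-n}=\overline{v_n},\qquad |v_n|\le C_ve^{-|n|^\gamma}.$$
For a frequency matrix $\omega\in\mathbb R^{d\times l}$ and a phase $\theta\in\mathbb T^l$, let
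$$\mathbf H_\theta=-\Delta+\sum_n v_ne^{in\cdot\theta}e^{i\,\omega n\cdot x}\qquad\text{on }L^2(\mathbb R^d).$$
The Bloch wave $\sum_n u(n)e^{in\cdot\theta}e^{i(k+\omega n)\cdot x}$ has energy $E$ when $H(k)u=Eu$, where
$$(H(k)u)(n)=|k+\omega n|^2u(n)+\sum_m v_{n-m}u(m)\qquad\text{on }\ell^2(\mathbb Z^l).$$
For $\|u\|_2=1$, its group velocity is $w(k,u)=2\sum_n(k+\omega n)|u(n)|^2$.

**Theorem A.** For almost every $\omega$ there is $E_*$ such that the following hold for every $\theta$.

1. The spectrum of $\mathbf H_\theta$ contains $[E_*,\infty)$.
2. The spectrum of $\mathbf H_\theta$ in $[E_*,\infty)$ is purely absolutely continuous.
3. For almost every $k$, the spectrum of $H(k)$ in $[E_*,\infty)$ is pure point. Each corresponding normalized eigenvector satisfies $|u(n)|\le C_ue^{-|n|^\sigma}$, with $\sigma=\sigma(d,l,\gamma)>0$, and $w(k,u)\ne0$.
4. If $\psi\in H^1(\mathbb R^d)$, $|x|\psi\in L^2$ and $1_{[E_*,\infty)}(\mathbf H_\theta)\psi\neq0$, then $\liminf_{t\to\infty}t^{-1}\big\||x|e^{-it\mathbf H_\theta}\psi\big\|>0$.

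**Theorem B.** Let $\Omega\subset\mathbb R^{d\times l}$ be a cube and let $\varepsilon>0$. Replace $v$ by $\lambda v$ with $\lambda\in\mathbb R$ sufficiently small. Then, for all $\omega\in\Omega$ outside a set of measure at most $\varepsilon$, statements 2–4 hold with $\mathbb R$ in place of $[E_*,\infty)$.

The exceptional sets of frequencies depend on the potential and are not explicit.

### Previous results

For periodic potentials, statements 1, 2 and 4 are due to Parnovski [P], Thomas [T] and Asch–Knauf [AK], respectively. For quasi-periodic potentials in dimension one, Dinaburg–Sinai [DS] found absolutely continuous spectrum at high energy. Eliasson [E] proved that there is no other spectrum there.

In dimension two, Karpeshina–Lee [KL] constructed a half-line of absolutely continuous spectrum for a class of limit-periodic potentials. Karpeshina–Shterenberg [KS] did so for a class of quasi-periodic ones. The strongest result is due to Karpeshina–Parnovski–Shterenberg [KPS]: for trigonometric polynomials, all $d\ge2$ and almost every $\omega$, the absolutely continuous spectrum contains a half-line.

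These works construct Bloch waves only for non-resonant momenta. They do not control the complementary subspace, so they do not exclude singular spectrum. Both pure absolute continuity and the extension to infinite Fourier series are left open in [KPS]. Ballistic transport was obtained in [KLSS, KPS2] for states with a component along the constructed waves.

At small coupling, Shi [S] excluded eigenvalues in a bounded energy window for frequency matrices of block form, and conjectured pure absolute continuity there. On $\mathbb Z^d$, localization at large coupling is known [B2, JLS], and Krüger [Kr] obtained some absolutely continuous spectrum at small coupling.

Statements 2–4 and Theorem B are new even for trigonometric polynomials in dimension two. Statement 1 is new beyond trigonometric polynomials. The proof does not use the results of [KPS].

### Method and credit

We analyse all momenta, including the resonant ones. The following ideas come from earlier work.

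- Elimination of frequencies by semi-algebraic geometry, and its combination with Cartan's estimate, are due to Bourgain, Goldstein and Schlag [BG, BGS, B2]. Lemmas 1 and 2 are variants of lemmas in [B2].
- The initial scale uses Bourgain's chain argument [B1], and the strong Diophantine condition and monotonicity in $k$ from [KPS].
- A Sard-type argument was used for the one-dimensional density of states in [GS]. The quantitative Sard theorem is due to Yomdin [Y].
- The passage from dual localization to transport follows ideas in [AK, GK].

The main new steps are the non-vanishing of the velocity of all Bloch waves at almost every momentum (Section 7), and a convexity argument showing that no Fermi surface is entirely destroyed by resonances (Section 9).

**Conventions.** Fix a cube $\Omega$. On $\mathbb Z^l$, $|n|$ is the sup norm, $Q_N=\{|n|\le N\}$, and $e_n$ is the standard basis. $H_N(k)$ is the compression of $H(k)$ to $Q_N$. Exponents written $C$ or $c$ depend only on $d,l$. A *fixed power* may also depend on $\gamma$. Other constants, and the meaning of "large", may further depend on $C_v$, $\Omega$ and the constant $\kappa$ of Section 4.

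## 2. Elimination of frequencies

A set $S\subset\mathbb R^p$ has *complexity at most $B$* if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. It is *$B$-tame* if also $S\subset[-B,B]^p$. A function is $B$-tame if its graph is. Throughout, $B$ is large, $p$ is bounded in terms of $d,l$, and subscripts denote fibres. We use three standard facts.

**(S1)** A set defined by a first-order formula in boundedly many real variables, from sets of complexity at most $B$, has complexity at most $B^C$ [BPR, Ch. 14]. This covers boundaries, distances, limits, derivatives, and sets of continuity or differentiability. It also gives *selection*: a point can be chosen in each nonempty fibre of a $B$-tame set by a $B^C$-tame function. Choose the midpoint of the first component, one coordinate at a time.

**(S2)** A $B$-tame subset of $\mathbb R$ has at most $B^C$ components. A semi-algebraic function is $C^1$ on an open subset of full measure of its domain. Hence, for a $B$-tame real function $g$ and an interval $J$,
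$$\int_{\{g\in J\}}|\nabla g|\le B^C|J|.$$
Indeed, on each coordinate line almost every value is taken at most $B^C$ times.

**(S3)** For $r\le1$, the $r$-neighbourhood of a $B$-tame set with empty interior has measure at most $B^Cr$. This is Wongkew's tube bound [W], applied to the product of the nonzero defining polynomials. Applied to boundaries, it gives the same bound for every $B$-tame set containing no ball of radius $r$.

**Lemma 1.** Let $S\subset\Omega\times\mathbb R^d\times\mathbb R^p$ be $B$-tame, $1\le M\le N$ and $0<\eta<1$. Outside a set of $\omega$ of measure at most $B^C(M^{-1}+N^l\eta^c)$, the inequality $|S_\omega|\le\eta$ implies the following for all $M\le|n|\le N$:

- if $p=0$, then $\omega n\notin S_\omega$;
- if $p\ge1$, then $|S_{\omega,\omega n}|\le B^C\eta^c$.

*Proof.* Let $p=0$. Choose $r=C\eta^{1/d}$ so that a ball of radius $r$ has measure greater than $\eta$. We may assume $r\le1$. On $\Omega\times[-2B,2B]^d$ put
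$$h(\omega,y)=\operatorname{dist}(y,\partial S_\omega\cup\{0\}).$$
Let $\Omega'$ be the set of $\omega$ for which $h$ is differentiable at some $(\omega,y)$ with $|\nabla_\omega h|>M/2$. Select such a point $y(\omega)$. Since $|\nabla_yh|\le1$, the chain rule gives
$$M/2\le|\nabla[h(\omega,y(\omega))]|+|Dy(\omega)|$$
almost everywhere on $\Omega'$. By (S2), $|\Omega'|\le B^C/M$.

Fix $n$. Almost everywhere, $h$ is positive and differentiable, and at such points $|\nabla_yh|=1$. By Fubini there is $y_0$ with $|y_0|\le r$ such that $(\omega,\omega n+y_0)$ is such a point for almost every $\omega$ with $\omega n\in[-B,B]^d$.

On this set of $\omega$, the function $g(\omega)=h(\omega,\omega n+y_0)$ is $B^C$-tame, uniformly in $n$. Its gradient $\nabla_\omega h+\nabla_yh\otimes n$ has norm at least $M/2$ almost everywhere off $\Omega'$. If $|S_\omega|\le\eta$ and $\omega n\in S_\omega$, then $g\le2r$. By (S2), such $\omega\notin\Omega'$ have measure at most $B^Cr$. Sum over $n$.

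For $p\ge1$, apply this to the set of $(\omega,y)$ for which $S_{\omega,y}$ contains a ball of radius $\eta^{1/(2p)}$. Its fibre has measure at most $C\eta^{1/2}$ when $|S_\omega|\le\eta$. Conclude by (S3). ∎

Put $\beta=\gamma/3$, $a=\lceil(l+2)/\beta\rceil$ and $J=d+2$. Let $b\ge4$ be a large integer depending only on $d,l$.

**Lemma 2.** Let $Y$ be a large integer, $I$ an interval, and $\mathcal B\subset\Omega\times I\times\mathbb R^d$ a $Y$-tame set. Put
$$N_0=Y,\qquad M_j=N_{j-1}^b,\qquad N_j=M_j^a.$$
Let $\eta$ be at most a sufficiently high fixed power of $1/Y$. Outside a set of $\omega$ of measure at most $1/Y$, the inequality $\sup_E|\mathcal B_{\omega,E}|\le\eta$ implies the following. For every $E\in I$ and $|k|\le Y$ there is $1\le j\le J$ with
$$k+\omega n\notin\mathcal B_{\omega,E}\qquad\text{for all }M_j\le|n|\le N_j.\tag{1}$$

*Proof.* Let $S$ be the set of $(\omega,y_1,\dots,y_J)$ such that, for some $E$ and $|k|\le Y$, all the points $k+y_j$ lie in $\mathcal B_{\omega,E}$. Define $S'$ likewise using $\partial\mathcal B_{\omega,E}$. Both sets are $Y^C$-tame, and
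$$\dim S'_\omega\le d+1+J(d-1)<Jd.$$
If $\sup_E|\mathcal B_{\omega,E}|\le\eta$, then $S_\omega$ lies within $C\eta^{1/d}$ of $S'_\omega$. So $|S_\omega|\le Y^C\eta^{1/d}$ by (S3).

Apply Lemma 1 successively to substitute $y_j=\omega n_j$, with $M_j\le|n_j|\le N_j$. Linear substitutions do not increase complexity. At step $j$ there are at most $(3N_{j-1})^{lJ}$ choices of the earlier vectors. So this step removes measure at most
$$(3N_{j-1})^{lJ}Y^C(M_j^{-1}+N_j^l\eta^c)\le(JY)^{-1}.$$
After step $J$, no tuple $(\omega n_1,\dots,\omega n_J)$ lies in $S_\omega$. ∎

## 3. Regular sites

Write $T=H(k)-E$, acting pointwise on polynomially bounded sequences. For $K\ge1$, call a site $n$ *$(L,K,\alpha)$-regular* if
$$|u(n)|\le K\max_{n+Q_L}|Tu|+\alpha\|u\|_\infty\qquad\text{for all bounded }u.$$
We say *$(L,K)$-regular* when $\alpha=1/4$, and *weakly $(L,K)$-regular* when $\alpha=1/2$. The following properties are immediate.

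- The site $n$ is regular at $k$ exactly when $0$ is regular at $k+\omega n$.
- Changing the diagonal of $T$ by at most $t$ on $n+Q_L$ increases $\alpha$ by at most $Kt$.
- Call $n$ *resonant* if $\big||k+\omega n|^2-E\big|<W:=1+4\|v\|_1$. A non-resonant site is $(0,1)$-regular.
- If $u$ is finitely supported on weakly $(L,K)$-regular sites, then
$$\|u\|_\infty\le2K\|Tu\|_\infty.\tag{2}$$

Put $\|u\|_{(n)}=\sup_m|u(m)|(1+|m-n|)^{-l}$.

**Lemma 3.** Let $G$ be large and $\log K\le G^\beta$. Suppose each $m\in n+Q_G$ with $u(m)\ne0$ is weakly $(L_m,K)$-regular, where $L_m\le G^\beta$ and $|Tu|\le F$ on $m+Q_{L_m}$. Then
$$|u(n)|\le2KF+e^{-G^\beta}\|u\|_{(n)}.$$

*Proof.* Normalize $\|u\|_{(n)}=1$ and let $g=\lfloor\sqrt G\rfloor$. Apply regularity at $m$ to $u1_{m+Q_g}$. By the decay of $v$, this truncation changes $Tu$ on $m+Q_{L_m}$ by at most $e^{-g^\gamma/4}$. Therefore
$$|u(m)|\le KF+Ke^{-g^\gamma/4}+\tfrac12\max_{m+Q_g}|u|\qquad(m\in n+Q_G).$$
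Iterating $g$ times gives $|u(n)|\le2KF+2Ke^{-g^\gamma/4}+2^{-g}(1+G)^l$. Since $\beta<\gamma/2$, the claim follows. ∎

Define
$$\mu_N(k,E)=\min\{\|Tu\|_2:\ \operatorname{supp}u\subset Q_N,\ \|u\|_2=1\}.$$
It is nonincreasing in $N$, and $\operatorname{dist}(E,\operatorname{spec}H_N(k))\le\mu_N$. Its square is the least eigenvalue of $1_{Q_N}T^21_{Q_N}$, whose entries are polynomials of degree at most $4$ in $(\omega,E,k)$. The condition $\mu_N<\delta$ is thus determined by the signs of the coefficients of a characteristic polynomial. It has complexity at most $4|Q_N|$.

**Lemma 4.** Let $G$ be large, $0\in\mathcal C\subset\mathbb Z^l$ and $\mathcal C+Q_{5G}\subset Q_N$. Suppose every $n$ with $0<\operatorname{dist}(n,\mathcal C)\le5G$ is $(L,K)$-regular, where $L,\log K\le G^\beta$. If
$$\mu_N(k,E)\ge\delta\ge N^{l+1}e^{-G^\beta},\qquad\delta\le1,$$
then $0$ is $(2N,N^{l+1}K/\delta)$-regular.

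*Proof.* Let $\|u\|_\infty=1$ and $F=\max_{Q_{2N}}|Tu|$. Let $\chi$ be the indicator of $\mathcal C+Q_{3G}$. On the collar $2G\le\operatorname{dist}(\cdot,\mathcal C)\le4G$, Lemma 3 gives $|u|\le2KF+e^{-G^\beta}$. We have
$$T(\chi u)(n)=\chi(n)Tu(n)+\sum_mv_{n-m}(\chi(m)-\chi(n))u(m).$$
In each nonzero term of the sum, one of $n,m$ lies in $Q_N$. Moreover, either $m$ lies in the collar or $|n-m|>G$. Hence
$$\delta|u(0)|\le\|T(\chi u)\|_2\le CN^l(KF+e^{-G^\beta}).\qquad∎$$

## 4. The initial scale at high energy

Put $\tau=d(dl+2)$. Let $\mathrm{DC}_\kappa$ be the set of $\omega\in\Omega$ such that
$$\Big|\sum_{i\le r}t_i\,\omega m_i\Big|\ge\kappa D^{-\tau}|t|\tag{3}$$
for all $D\ge1$, $r\le d$, $t\in\mathbb R^r$ and linearly independent $m_1,\dots,m_r\in Q_D$.

Almost every $\omega\in\Omega$ lies in some $\mathrm{DC}_\kappa$. Indeed, for $\mathbf m\in\mathbb Z^{l\times d}$ of rank $d$, $\det(\omega\mathbf m)$ is a nonzero integer polynomial of degree $d$ in $\omega$. By the Remez inequality, its modulus is less than $\varepsilon$ on a set of measure at most $C\varepsilon^{1/d}$. Borel–Cantelli gives $|\det(\omega\mathbf m)|\ge c_\omega|\mathbf m|^{-d(dl+1)}$, which implies (3) for $r=d$. For $r<d$, adjoin coordinate vectors.

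Let $\rho$ be a large integer, $I=[\rho^2,16\rho^2]$, and $L_0=\lfloor\rho^{1/(20(l+\tau))}\rfloor$.

**Lemma 5.** Let $E\in I$ and $e^{-(\log\rho)^6}\le\delta\le1$.

(a) The set $\{k:\mu_{L_0}(k,E)<\delta\}$ lies in $\{\rho/2\le|k|\le5\rho\}$ and has measure at most $\rho^{d+l}\delta$.

(b) If $\omega\in\mathrm{DC}_\kappa$ and $\mu_{L_0}(k,E)\ge\delta$, then $0$ is $(2L_0,\rho^{l+1}/\delta)$-regular.

*Proof.* (a) If $\mu_{L_0}<1$, then $Q_{L_0}$ contains a resonant site, so $\rho/2\le|k|\le5\rho$. In this region the radial derivative of $H_{L_0}(k)$ is at least $\rho/2$. Thus, on each ray, each eigenvalue is within $\delta$ of $E$ on a set of length at most $4\delta/\rho$.

(b) Let $G=\lfloor L_0^c\rfloor$ with $c$ small. A *chain* is a sequence of distinct resonant sites $n_j$ with steps of length at most $5G$. Put $\xi_j=k+\omega n_j$. Subtracting two resonance conditions gives
$$|\xi_j\cdot\omega(n_i-n_j)|\le C|n_i-n_j|^2.$$
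Suppose a space $F\subset\mathbb R^l$ of dimension at most $d$ has a basis of differences $n_i-n_j\in Q_D$, where $j$ is fixed and $D\ge G$. Let $P$ be the orthogonal projection onto $\omega F$. Expanding in this basis and using (3), we get
$$|P\xi_j|\le D^C,\qquad |m|\le D^C|\omega m|\quad(m\in F).\tag{4}$$

Let $t_1=1$ and $t_{r+1}=(5Gt_r)^{C_0}$, with $C_0$ a large integer. We claim that, for $r\le d$, the steps of any chain with $t_r$ steps span a space of dimension at least $r$. This is clear for $r=1$.

Assume the claim for some $r<d$, and suppose a chain with $t_{r+1}$ steps spans a space $F$ of dimension at most $r$. Every site belongs to a subchain with $t_r$ steps, and this subchain must span $F$. So (4) holds for every $j$, with $D=5Gt_r$. Since $\xi_j-\xi_0\in\omega F$, it follows that $|n_j-n_0|\le D^C$. The chain then has fewer than $t_{r+1}$ sites, a contradiction.

By the claim and (4), a chain with $t_d$ steps would have $|\xi_0|\le G^C<\rho/2$. This is impossible, so every chain has at most $G^C$ steps.

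Let $\mathcal C$ consist of $0$ and the resonant sites reachable from $0$ through resonant sites by steps of length at most $5G$. Then $\mathcal C+Q_{5G}\subset Q_{L_0}$. All other sites within $5G$ of $\mathcal C$ are non-resonant. Apply Lemma 4. ∎

## 5. Multiscale analysis

Let $A=(l+2)(ab)^J$. For a large integer $X$, put $X_s=X^{A^{s-1}}$ and
$$\eta_1=e^{-(\log X)^2},\quad K_1=e^{(\log X)^3},\quad\eta_2=e^{-(\log X)^4},\quad K_2=e^{(\log X)^5},$$
$$\eta_s=e^{-X_{s-1}^2},\qquad K_s=e^{X_s}\qquad(s\ge3).$$
For each $q$, provided $X$ or $s$ is large enough,
$$X_s^q\le K_s\le e^{X_s},\qquad\eta_s\le X_s^{-q},\qquad\eta_{s+1}\le K_s^{-q}.\tag{5}$$
We use (5) freely to absorb fixed powers.

*Starting data* consist of a compact interval $I\subset[-X,X]$, a set $\Omega_*\subset\Omega$, and sets $\mathcal B_1,\mathcal B_2$ such that, for $s=1,2$, $\omega\in\Omega_*$ and $E\in I$:

(a) $\mathcal B_s\subset\Omega\times I\times\{|k|\le X\}$ is $X_s$-tame;

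(b) its fibre satisfies $|\mathcal B_s(\omega,E)|\le\eta_s$;

(c) if $k\notin\mathcal B_s(\omega,E)$, then $0$ is $(X_s,K_s)$-regular.

We use two examples.

- **High energy.** Take $I=[\rho^2,16\rho^2]$, $X=\rho^{l+3}$, $\Omega_*=\mathrm{DC}_\kappa$ and $\mathcal B_s=\{\mu_{L_0}<K_s^{-1/2}\}$. These are starting data by Lemma 5.
- **Small coupling.** Fix $I$, take $X$ large, and assume $\|v\|_1\le1/(4K_2)$. Take $\Omega_*=\Omega$ and $\mathcal B_s=\{\,||k|^2-E|<1/K_s\}$.

**Proposition 6.** There are sets $\mathcal B_s$, $s\ge3$, such that, after removing measure at most $2/X$ from $\Omega_*$, (a)–(c) hold for all $s$. Moreover, for $s\ge3$:

(d) if $k\in\mathcal B_s(\omega,E)$, then $\mu_{X_s}(k,E)\le\eta_s$.

We use Cartan's estimate [L, Ch. I, Thm. 11] in the following form. If $f$ is holomorphic and $|f|\le e^{h_0}|f(0)|\neq0$ on $|z|\le6r$, then
$$\big|\{t\in[-r,r]:|f(t)|\le e^{-h}|f(0)|\}\big|\le Cre^{-h/h_0}.$$

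*Proof.* Suppose the sets are constructed up to $s\ge2$. Put $Y=X_s$ and $K=K_{s-1}$. Apply Lemma 2 to $\mathcal B_{s-1}$, removing measure at most $1/Y$. With $\delta_j=e^{-M_j^{l+1}}$, define
$$\mathcal B_{s+1}=\bigcup_{j\le J}\big\{(\omega,E,k):|k|\le X,\ \text{(1) holds for }\mathcal B_{s-1}\text{ and }j,\ \mu_{N_j}(k,E)<\delta_j\big\}.$$
Its complexity is at most $N_J^{l+2}=X_{s+1}$, so (a) holds. Property (d) is clear.

For (c), the site $0$ is non-resonant if $|k|>X$. Otherwise choose $j$ by Lemma 2. Apply Lemma 4 with $\mathcal C=Q_{M_j}$, $N=N_j$, $G=\lfloor N_j/6\rfloor$ and $\delta=\delta_j$. Its hypotheses hold because $a\beta\ge l+2$.

For (b), fix $\omega,E,j$ and drop the index $j$. Let $k_0$ satisfy (1) and $|k_0|\le X$. Put
$$\Lambda=Q_N\setminus Q_M,\qquad m=|Q_M|,\qquad R(k)=1_{Q_N}(H(k)-E)^21_{Q_N}.$$
The polynomial $R$ and its first derivatives have norm at most $K$ for complex $k$ with $|k-k_0|\le1$. By (2), $R_{\Lambda\Lambda}(k_0)\ge K^{-4}$. Hence $\|R_{\Lambda\Lambda}^{-1}\|\le2K^4$ on the complex ball $|k-k_0|\le K^{-6}$.

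On this ball the $m\times m$ Schur complement $S(k)$ of $R_{\Lambda\Lambda}$ is holomorphic, and
$$\|S\|\le K^7,\qquad\|S^{-1}\|\le\|R^{-1}\|\le K^{11}(1+\|S^{-1}\|).$$
So $f=\det S$ satisfies $|f|\le e^{7Ym}$. At real points with $\mu_N<\delta$, either $S$ is singular or $\|S^{-1}\|\ge1/\delta$. At those points $|f|\le\delta e^{7Ym}$.

Put $r=K^{-7}$. By (5), $|Q_N|\eta_s$ is smaller than the volume of $B(k_0,r)$. Thus some real $k_1$ in that ball has $k_1+\omega n\notin\mathcal B_s(\omega,E)$ for all $n\in Q_N$. By (2), $R(k_1)\ge K_s^{-4}$, and so $|f(k_1)|\ge e^{-4Ym}$.

Apply Cartan's estimate on the lines through $k_1$, with $h_0=11Ym$ and $h=M^{l+1}-h_0$. In polar coordinates it gives
$$|\{k\in B(k_0,r):\mu_N(k,E)<\delta\}|\le Cr^de^{-cM/Y}.$$
The set of all admissible $k_0$ is covered by $C(X/r)^d$ such balls. Since $M\ge Y^4$, we obtain $|\mathcal B_{s+1}(\omega,E)|\le e^{-Y^2}$. ∎

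## 6. Completeness of the Bloch waves

Let $I'$ be the open interval obtained by shortening $I$ by $1$ at each end. For $s\ge3$ put
$$P_s=X_{s+1}^a,\qquad L_s=P_s^b.$$
Let $\Pi_E$ denote the eigenprojections of $H(k)$, and put
$$\Theta_k(n,m)=\sum_{E\in I'}\|\Pi_Ee_n\|\,\|\Pi_Ee_m\|\le1.$$

**Proposition 7.** After removing further measure at most $2/X$ from $\Omega_*$, the following hold. For almost every $k$, the spectrum of $H(k)$ in $I'$ is pure point, and the corresponding eigenvectors are $O(e^{-|n|^\sigma})$, where $\sigma=\beta/(3Ab)$. Moreover, for every $q$ and every unit ball $B\subset\mathbb R^d$,
$$\int_B\Theta_k(n,m)\,dk\le C_q(1+|n-m|)^{-q}.\tag{6}$$

(The proof gives a Borel majorant of $\Theta$ satisfying (6), which is all we use.)

*Proof.* Consider
$$S=\{(\omega,y,k):k+y\in\mathcal B_s(\omega,E)\text{ for some }E\in I\cap\operatorname{spec}H_{3P_s}(k)\}.$$
The eigenvalue condition forces $|k|\le CP_s$, so $S$ is $P_s^C$-tame. For $\omega\in\Omega_*$ we have $|S_\omega|\le P_s^C\eta_s$. By Lemma 1, after removing measure at most $1/X_s$, the set
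$$\mathcal K_s=\bigcup_{L_s\le|n|\le3L_{s+1}}S_{\omega,\omega n}$$
has measure at most $\eta_s^c$.

For $k\notin\mathcal K_s$ and $E\in I'$, at least one of the following holds:

(α) all sites of $Q_{2P_s}$ are $(X_{s+1},K_{s+1})$-regular;

(β) all sites with $L_s\le|n|\le3L_{s+1}$ are weakly $(X_s,K_s)$-regular.

Indeed, if (α) fails, then (c) and (d) give $\mu_{3P_s}(k,E)\le\eta_{s+1}$. So $H_{3P_s}(k)$ has an eigenvalue $E'\in I$ within $\eta_{s+1}$ of $E$. The sites in (β) are regular at $E'$ because $k\notin\mathcal K_s$. They are weakly regular at $E$ because $K_s\eta_{s+1}\le1/4$.

Let $Tu=0$, and apply Lemma 3 with $G=P_s$. It gives
$$|u(n)|\le e^{-P_s^\beta}\|u\|_{(n)}\tag{7}$$
for $|n|\le P_s$ in case (α), and for $2L_s\le|n|\le2L_{s+1}$ in case (β).

Almost every $k$ lies in only finitely many $\mathcal K_s$. For such $k$, let $u\ne0$ solve $Tu=0$ with $\|u\|_{(0)}<\infty$. By (7), case (α) fails for all large $s$. So (β) holds, and $u(n)=O(e^{-|n|^\sigma})$.

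Such solutions exist for spectrally almost every $E$. To see this, let $\nu_{mn}$ be the matrix spectral measures of $H(k)$, and put $\nu=\sum_m(1+|m|)^{-2l}\nu_{mm}$. The densities $d\nu_{mn}/d\nu$ are bounded by $(1+|m|)^l(1+|n|)^l$. For $\nu$-almost every $E$, their columns solve $Tu=0$ and are not all zero. Thus $\nu|_{I'}$ is carried by eigenvalues.

Finally, any orthonormal family satisfies $\sum_j\|u_j\|_{(n)}^2\le C$, by Bessel's inequality. Split the eigenvalues according to (α) and (β), and use (7) and Cauchy–Schwarz. This gives
$$\Theta_k(n,0)\le Ce^{-P_s^\beta}+1_{\mathcal K_s}(k)\qquad(2L_s\le|n|\le2L_{s+1}).$$
Since $\Theta_k(n,m)=\Theta_{k+\omega m}(n-m,0)$, estimate (6) follows. ∎

## 7. The velocity does not vanish

Fix $\omega\in\Omega_*$. The idea is that a finite-volume eigenvalue has a small gradient only near polynomially many energies. By Proposition 6, each such energy accounts for a superpolynomially small set of momenta.

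**Proposition 8.**

(a) For almost every $k$, every normalized eigenvector of $H(k)$ with eigenvalue in $I'$ has nonzero velocity.

(b) If $Z\subset I'$ is a Borel null set, then $1_Z(H(k))=0$ for almost every $k$.

*Proof.* For an integer $R$, let $\Gamma$ be the set of $(k,E,u)$ with
$$|k|\le R,\quad E\in I,\quad\|u\|_2=1,\quad|u(n)|\le Re^{-|n|^\sigma},\quad H(k)u=Eu.$$
It is compact, and $w$ is continuous on it. By Proposition 7 it suffices to work on $\Gamma$, for each $R$.

(a) Let $F$ be the projection of $\Gamma\cap\{w=0\}$ to $k$-space. Take $L=X_s^{\lceil4/\sigma\rceil}$ with $s$ large, and put $\varepsilon=e^{-L^{\sigma/2}}$. By truncation, each $k\in F$ admits $E\in I$ and a unit vector $u$ supported in $Q_L$ with
$$\|(H(k)-E)u\|\le\varepsilon,\qquad|\langle u,\nabla H_L(k)u\rangle|\le\varepsilon.\tag{8}$$

On $|k|\le R$, write $H_L=\sum_i\lambda_i\pi_i$, where $\lambda_1\le\lambda_2\le\cdots$. For a repeated eigenvalue, assign the full eigenprojection to its first index and zero to the others.

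The $\lambda_i$ are $L^C$-tame, by Descartes' rule of signs for the characteristic polynomial. So are the real and imaginary parts of the entries of the $\pi_i$. This follows from (S1) and Cramer's rule, since the eigenprojection is
$$\lim_{t\to0}t^2\big((H_L-\lambda_i)^2+t^2\big)^{-1}.$$
By (S2) and Markov's inequality, outside a set $F_1$ of measure at most $L^C\varepsilon^{1/4}$ these functions are differentiable and satisfy
$$\sum_i\|\nabla\pi_i\|\le\varepsilon^{-1/2},\qquad|\lambda_i-\lambda_j|\le2\sqrt\varepsilon\ \Rightarrow\ |\nabla\lambda_i-\nabla\lambda_j|\le\varepsilon^{1/4}.$$

Let $k\in F\setminus F_1$. Since $\sum_i\pi_i=1$,
$$\langle u,\nabla H_Lu\rangle=\sum_i\nabla\lambda_i\,\|\pi_iu\|^2+\sum_i(\lambda_i-E)\langle u,(\nabla\pi_i)u\rangle.$$
We have $\nabla\pi_i=\pi_i\nabla\pi_i+(\nabla\pi_i)\pi_i$ and $|\lambda_i-E|\,\|\pi_iu\|\le\varepsilon$. Hence the last sum is $O(\sqrt\varepsilon)$. The indices with $|\lambda_i-E|>\sqrt\varepsilon$ carry total weight $\sum\|\pi_iu\|^2\le\varepsilon$, and all $|\nabla\lambda_i|\le CL$. Choose $j$ with $|\lambda_j-E|\le\varepsilon$. It follows from (8) that $|\nabla\lambda_j|\le\varepsilon^{1/5}$.

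Let $Z_j$ be the set of values of $\lambda_j$ at points where it is differentiable with $|\nabla\lambda_j|\le\varepsilon^{1/5}$. For $t\in Z_j$, select such a point $k(t)$ with $\lambda_j(k(t))=t$. Then $1\le\varepsilon^{1/5}|k'(t)|$ almost everywhere. By (S2), $Z_j$ consists of at most $L^C$ intervals and points, of total length at most $L^C\varepsilon^{1/5}$.

Thus the energy in (8) lies within $\varepsilon^{1/6}$ of one of at most $L^C$ points $E'\in I$, chosen independently of $k$. Then $\|(H(k)-E')u\|\le2\varepsilon^{1/6}$. Since $\varepsilon\le e^{-X_s^2}$, inequality (2) forces $k+\omega n\in\mathcal B_s(\omega,E')$ for some $n\in Q_L$. Therefore
$$|F|\le L^C(\varepsilon^{1/4}+\eta_s),$$
which tends to $0$ as $s\to\infty$.

(b) Any two points of $\Gamma$ satisfy
$$(E-E')\langle u',u\rangle=(k-k')\cdot\sum_n(k+k'+2\omega n)\overline{u'(n)}u(n).$$
On a small compact neighbourhood in $\Gamma$ of a point with velocity $w_0\ne0$, this gives
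$$|E-E'-w_0\cdot(k-k')|\le\tfrac12|w_0||k-k'|.$$
There $E$ is a Lipschitz function of $k$, and it is bi-Lipschitz on each line parallel to $w_0$. By Fubini, the corresponding set of $k$ with $E\in Z$ is null. Countably many such neighbourhoods cover $\Gamma\cap\{w\ne0\}$. Together with (a) and Proposition 7, this proves (b). ∎

## 8. Return to $L^2(\mathbb R^d)$

**Proposition 9.** Let $\omega\in\Omega_*$ and let $\theta$ be arbitrary. Then statements 2 and 4 of Theorem A hold with $I'$ in place of $[E_*,\infty)$.

*Proof.* Let a hat denote the unitary Fourier transform in $x$, and let $d\theta$ be normalized. The map
$$(UF)(k,n)=\int e^{-in\cdot\theta}\widehat F(\theta,k+\omega n)\,d\theta$$
is unitary from $L^2(\mathbb T^l\times\mathbb R^d)$ to $L^2(\mathbb R^d;\ell^2)$. It conjugates $\int^\oplus\mathbf H_\theta\,d\theta$ to $\int^\oplus H(k)\,dk$, and $-i\nabla$ to multiplication by $k+\omega n$.

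Call a bounded family $D_\theta$ *dual* to $D(k)$ if $U$ conjugates their direct integrals. Let $\hat f$ be bounded with compact support. The $n$th Fourier coefficient of $\theta\mapsto D_\theta f$ has norm $\|D(\cdot)_{n0}\hat f\|_2$. So, if $D_\theta$ is strongly continuous in $\theta$,
$$\sup_\theta\|D_\theta f\|\le\sum_n\|D(\cdot)_{n0}\hat f\|_2.\tag{9}$$

*Absolute continuity.* Let $Z\subset I'$ be compact and null. Choose $\phi_j\in C_c(I')$ with $1_Z\le\phi_j\le1$ and $\phi_j\to1_Z$ pointwise. For almost every $k$, the entries $\phi_j(H(k))_{n0}$ are bounded by $\Theta_k(n,0)$, and they tend to $0$ by Proposition 8(b). By (6), (9) and dominated convergence,
$$\|1_Z(\mathbf H_\theta)f\|\le\|\phi_j(\mathbf H_\theta)f\|\to0$$
for every $\theta$. Such $f$ are dense, so $\mathbf H_\theta$ has no singular spectrum in $I'$.

*Transport.* Fix $\phi\in C_c^\infty(I')$ with $0\le\phi\le1$. For a component $p$ of $-i\nabla$, put
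$$\bar p_t=\frac1t\int_0^te^{is\mathbf H_\theta}pe^{-is\mathbf H_\theta}ds,\qquad B_{t,\theta}=\phi(\mathbf H_\theta)\,\bar p_t\,\phi(\mathbf H_\theta).$$
The operators $B_{t,\theta}$ are uniformly bounded and continuous in $\theta$. For almost every $k$, their duals converge strongly to
$$B(k)=\sum_E\phi(E)^2\,\Pi_Ep\Pi_E.$$
For bounded $k$, the $(n,0)$ entries of the duals are at most $C\sum_m\Theta_k(n,m)(1+|m|)\Theta_k(m,0)$. By (6) and Hölder's inequality, the local $L^2$ norms of these majorants are summable in $n$. So (9), applied to $B_t-B_{t'}$, shows that $B_{t,\theta}$ converges strongly and uniformly in $\theta$. The limit $B_\theta$ is strongly continuous and dual to $B(k)$.

Let $\mathcal V_\theta$ be the sum of $B_\theta^2$ over the $d$ components $p$, and put
$$D^\varepsilon_\theta=\varepsilon(\mathcal V_\theta+\varepsilon)^{-1}\phi(\mathbf H_\theta).$$
The dual $\mathcal V(k)$ preserves each eigenspace of $H(k)$. By Proposition 8(a), it is injective on those with $\phi(E)\ne0$. Hence the entries $D^\varepsilon(k)_{n0}$ are bounded by $\Theta_k(n,0)$ and tend to $0$ with $\varepsilon$. By (9), $D^\varepsilon_\theta\to0$ strongly for every $\theta$.

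Now let $\psi\in H^1$ with $|x|\psi\in L^2$. By [RS], componentwise,
$$e^{it\mathbf H_\theta}xe^{-it\mathbf H_\theta}\psi=x\psi+2t\,\bar p_t\psi.$$
If the lower limit in statement 4 is zero, then $\bar p_t\psi\to0$ for all components along some sequence $t\to\infty$. Conservation of energy gives $\|[\bar p_t,e^{is\mathbf H_\theta}]\psi\|\le C_\psi|s|/t$. Integrating against $\hat\phi(s)$ shows that $B_\theta\psi=0$, so $\mathcal V_\theta\psi=0$. Consequently
$$\langle\psi,\phi(\mathbf H_\theta)f\rangle=\langle\psi,D^\varepsilon_\theta f\rangle\to0.$$
Since $f$ and $\phi$ were arbitrary, $1_{I'}(\mathbf H_\theta)\psi=0$. ∎

## 9. Absence of gaps

In this section we use the high-energy starting data. We show that, after removing further measure at most $2/X$ from $\Omega_*$, every $E\in I$ is in the spectrum.

### 9.1 Approximate Fermi surfaces

For $s\ge3$, call $k$ *$(s,\alpha)$-isolated* if $|k|\le X$ and every site $0<|n|\le L_s$ is
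$$\big(\min(X_{s-1},|n|-1),\,K_{s-1},\,\alpha\big)\text{-regular}.$$
None of these regularity inequalities involves $(Tu)(0)$.

Put $\Lambda=Q_{P_s}\setminus\{0\}$, and let $T^\circ:\ell^2(\Lambda)\to\ell^2(\mathbb Z^l\setminus\{0\})$ be the corresponding block of $T$. Where $T^\circ$ is injective, let $u_s$ minimize $\sum_{n\ne0}|Tu(n)|^2$ among vectors supported in $Q_{P_s}$ with $u(0)=1$. Put
$$f_s=\langle u_s,Tu_s\rangle.$$
By Cramer's rule, $f_s$ is a real rational function of $(\omega,E,k)$ of degree at most $P_s^C$.

**Lemma 10.** At an $(s,\frac12)$-isolated point, $f_s$ is defined. With $\varepsilon_s=e^{-X_{s+1}}$, it satisfies
$$\|u_s\|+\sum_{j\le3}|\nabla^jf_s|\le K_{s-1}^C,\qquad\|Tu_s-f_se_0\|\le\varepsilon_s.\tag{10}$$

*Proof.* As in (2), $T^{\circ*}T^\circ\ge K_{s-1}^{-4}$. Differentiating the least-squares formula for $u_s$ gives the first bound.

Let $z$ be $Tu_s$ with its entry at $0$ replaced by zero. Comparison with $u=e_0$ gives $\|z\|\le\|v\|_1$. The normal equations say that $Tz=0$ on $\Lambda$. Lemma 3, with $G=\lfloor P_s/4\rfloor$, gives $|z|\le Ce^{-G^\beta}$ on $Q_{P_s/2}$. Therefore
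$$\|z\|^2=\langle z,Tu_s\rangle=\langle Tz,u_s\rangle=\overline{(Tz)(0)}\le Ce^{-G^\beta}.$$
Since $f_s=(Tu_s)(0)+\langle u_s,z\rangle$, the second bound follows. ∎

### 9.2 A convex Fermi surface is not entirely resonant

Call $z\in\mathbb R^d$ a *$t$-centre* (for given $s,\omega,E$) if $|z|\le X$, $f_s(z)=0$, and on $B(z,t)$ the function $f_s$ is defined and satisfies
$$1\le|\nabla f_s|\le X,\qquad\partial_df_s\ge\tfrac9{10}|\nabla f_s|,\qquad\nabla^2f_s\ge1.$$
Its *cap* is $\{f_s=0\}\cap B(z,t)$. Each vertical line meets the cap at most once.

By the implicit function theorem, the cap contains a graph $\Gamma_z\subset B(z,t/3)$ through $z$. This is the graph of a function $\varphi$ on a ball of radius $t/4$ in $\mathbb R^{d-1}$, with
$$|\nabla\varphi|\le\tfrac12,\qquad\nabla^2\varphi\le-1/X.$$
Put $t_s=K_{s-1}^{-3}$.

**Lemma 11.** For $s\ge3$, after removing measure at most $1/X_s$ from $\Omega_*$, the following holds. For every $E\in I$ and every $t_s$-centre $z$, there is $k\in\Gamma_z$ with
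$$k+\omega n\notin\mathcal B_s(\omega,E)\qquad\text{for all }L_s\le|n|\le L_{s+1}.$$

*Proof.* Put $K=K_{s-1}$, $t=t_s^d$ and $r=C\eta_s^{1/d}$. By (5), $r$ is smaller than any required fixed power of $1/K$.

Let $\mathcal Y_{\omega,E}$ be the set of $y$ that translate the cap of some $t$-centre into $\mathcal B_s(\omega,E)$. Put $\mathcal Y_\omega=\bigcup_{E\in I}\mathcal Y_{\omega,E}$. These are fibres of $P_s^C$-tame sets. Fix $\omega\in\Omega_*$.

*Step 1: each $\mathcal Y_{\omega,E}$ is covered by $K^C$ balls of radius $\sqrt r$.*

Take a maximal $t/2$-separated family of $t$-centres. It has at most $K^C$ members, and every cap of radius $t$ contains the graph attached to one of them. So it suffices to consider one such graph $\Gamma$.

If $\Gamma+y\subset\mathcal B_s(\omega,E)$, thicken $\Gamma+y$ vertically by $[0,r]$. The thickened set has measure $ct^{d-1}r$. It lies in the $r$-neighbourhood of $\mathcal B_s(\omega,E)$, whose measure is at most $X_s^Cr$ by (S3).

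Consider two translates differing by $\zeta=(\zeta',\zeta_d)$ with $|\zeta|\ge\sqrt r$. Their thickenings can meet only where
$$|\varphi(x+\zeta')-\varphi(x)-\zeta_d|\le r.$$
This forces $|\zeta'|\ge\sqrt r/2$. The derivative of $\varphi(x+\zeta')-\varphi(x)$ in the direction of $\zeta'$ is at most $-|\zeta'|/X$. So the intersection has measure at most $CXr^{3/2}$.

For $p$ such translates that are pairwise $\sqrt r$-separated, inclusion–exclusion gives
$$cp\,t^{d-1}r-Cp^2Xr^{3/2}\le X_s^Cr.$$
This is false for $p=\lceil K^{3d^2}\rceil$, which proves Step 1.

*Step 2: $|\mathcal Y_\omega|\le P_s^Cr^{1/3}$.*

Select $E(y)$ with $y\in\mathcal Y_{\omega,E(y)}$. The interior points of $\mathcal Y_\omega$ at which $E(\cdot)$ is continuous form a $P_s^C$-tame subset of full measure. By (S3), it suffices to show that this subset contains no ball of radius $r^{1/3}$.

Suppose it does. Since $d\ge2$, it contains a closed square of side $r^{1/3}$ parallel to the $(y_1,y_2)$-plane. On this square put $E_0=\max_{y_1}\min_{y_2}E(y)$. Every column has a point with $E\le E_0$, and some column has $E\ge E_0$ throughout.

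Either every column meets $\{E=E_0\}$, or some column has $E<E_0$ throughout. In the second case every row meets $\{E=E_0\}$. In both cases a coordinate projection of $\mathcal Y_{\omega,E_0}$ contains an interval of length $r^{1/3}$. This contradicts Step 1.

*Step 3.* By Lemma 1, after removing measure at most $1/X_s$, we have $\omega n\notin\mathcal Y_\omega$ for all $L_s\le|n|\le L_{s+1}$.

Suppose the sets $\mathcal B_s(\omega,E)-\omega n$, for these $n$, cover $\Gamma_z$ for some $t_s$-centre $z$. For one $n$, the covered part of $\Gamma_z$ then has a projection of measure at least $ct_s^{d-1}/|Q_{L_{s+1}}|$. This projection is $P_s^C$-tame, so by (S3) it contains a ball of radius $t$. The point of $\Gamma_z$ over the centre of that ball is a $t$-centre whose cap is covered. Hence $\omega n\in\mathcal Y_\omega$, a contradiction. ∎

### 9.3 The first Fermi surface

**Lemma 12.** For each $\omega\in\mathrm{DC}_\kappa$ and $E\in I$ there is a $(3,\frac14)$-isolated point $k_2$ with $|k_2|=\sqrt E+O(1)$, whose direction is within $1/9$ of $(0,\dots,0,1)$. On $B(k_2,2t_3)$ there are finitely supported vectors $u_2$ with $u_2(0)=1$ and a real function $f_2$ such that:

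- $f_2(k_2)=0$;
- (10) holds for $s=2$, with $\varepsilon_2=Ce^{-L_0^\gamma/2}$;
- the gradient and Hessian of $f_2-|k|^2$ have norm at most $1/4$.

*Proof.* By (3), there is a unit vector $\nu$ within $1/10$ of $(0,\dots,0,1)$ with
$$|\nu\cdot\omega n|\ge\rho^{-1/10}\qquad(0<|n|\le2L_0).$$
Indeed, the excluded directions have measure $O(L_0^{l+\tau}\rho^{-1/10})=o(1)$.

For complex $k$ within $\rho^{3/4}$ of $\pm\sqrt E\,\nu$, these $n$ satisfy $\big|2k\cdot\omega n+|\omega n|^2\big|\ge\rho^{9/10}$. So $H_{2L_0}(k)$ has a simple eigenvalue $\lambda(k)=k\cdot k+q(k)$, with $q$ holomorphic and bounded. By Cauchy's estimates, $\nabla^jq=O(\rho^{-3j/4})$ on the balls of half the radius.

Normalize the eigenvector by $\phi(0)=1$. Its Neumann series converges in $\ell^1$ with weight $e^{|n|^\gamma/2}$. This gives
$$\|\phi-e_0\|_1\le C\rho^{-9/10},\qquad\|(H(k)-\lambda(k))\phi\|_1\le\varepsilon_2.$$
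Put $\delta=K_1^{-1/2}$. Pairing $Tu$ with $\phi$ shows that, for real $k$ in these balls,
$$|\lambda(k)-E|\ge\delta\quad\Longrightarrow\quad0\text{ is }(2L_0,2/\delta)\text{-regular}.\tag{11}$$

Near $\sqrt E\,\nu$, the surface $\lambda=E$ contains a graph $k(x)=x+\varphi(x)\nu$, where $x\perp\nu$ and $|x|\le1$. Implicit differentiation gives
$$\varphi=\sqrt E+O(\rho^{-1}),\qquad\nabla\varphi=O(\rho^{-1}),\qquad\nabla^2\varphi=-E^{-1/2}(\mathrm{Id}+o(1)).$$
On this graph, the sites $0<|n|\le2L_0$ are non-resonant.

Let $2L_0<|n|\le L_3$, and write $y=\omega n=y'+y_\nu\nu$ with $y'\perp\nu$. We claim that $n$ is $(2L_0,K_1)$-regular at $k(x)$, except on a set of $x$ of measure at most $\sqrt\delta$ times a fixed power of $\rho$. We may assume that $n$ is resonant for some $x$. Then $|k(x)+y|=\sqrt E+O(1)$ for all $x$.

*Case $|y'|\ge\rho^{1/2}$.* The derivative of $H_{L_0}(k(x)+y)$ in the direction of $y'$ is diagonal, with entries $2|y'|+O(L_0)\ge\rho^{1/2}$. Hence $\mu_{L_0}(k(x)+y,E)<\delta$ only on a set of measure at most $CL_0^l\delta$. Apply Lemma 5(b).

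*Case $|y'|<\rho^{1/2}$.* Now $k(x)+y$ stays within $2\rho^{1/2}$ of one of the points $\pm\sqrt E\,\nu$. Consider
$$g(x)=\lambda(k(x)+y)-E=2x\cdot y'+2\varphi(x)y_\nu+|y|^2+\big[q(k(x)+y)-q(k(x))\big].$$
The first two derivatives of the bracket are $O(\rho^{-3/2}|y|)$. For the plus sign this follows from the mean value theorem, and for the minus sign from $|y|\ge\rho$.

If $|y'|\ge|y_\nu|$, the derivative of $g$ in the direction of $y'$ is at least $|y|$. Otherwise every second directional derivative of $g$ has modulus at least $c|y|/\rho$. In both cases,
$$|\{x:|g(x)|<\delta\}|\le C(\delta\rho/|y|)^{1/2}.$$
Since $|y|\ge\kappa L_3^{-\tau}$, the claim follows from (11).

The number of sites considered is at most a fixed power of $\rho$. So some point $k_2=k(x)$ is $(3,\frac14)$-isolated.

On the complex ball $|k-k_2|\le\rho^{-1/5}$, let $u_2$ be supported in $Q_{2L_0}$, with $u_2(0)=1$ and $Tu_2=0$ on $Q_{2L_0}\setminus\{0\}$. Put $f_2=(Tu_2)(0)$. For real $k$ this equals $\langle u_2,Tu_2\rangle$, so it is real. It vanishes at $k_2$.

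The diagonal entries of $T$ on $Q_{2L_0}\setminus\{0\}$ have modulus at least $\rho^{9/10}/2$. The same Neumann series therefore gives $\|u_2\|\le2$, the residual bound in (10), and
$$f_2=k\cdot k-E+v_0+O(\rho^{-9/10}).$$
Cauchy's estimates give the derivative bounds. ∎

### 9.4 Induction

Remove the exceptional sets of Lemma 11 for all $s\ge3$. Fix $\omega\in\Omega_*$ and $E\in I$, and put $\alpha_s=\frac12-2^{-s}$. We construct nested balls $B_s=B(k_s,2t_{s+1})$, $s\ge2$, such that:

- $k_s$ is $(s+1,\alpha_s)$-isolated and $f_s(k_s)=0$;
- on $B_s$, (10) holds, and the gradient and Hessian of $f_s-|k|^2$ have norm at most $\alpha_s$.

Lemma 12 is the case $s=2$. Assume the statement for $s$.

Moving $k$ within $B_s$ changes the relevant diagonal entries by at most $CL_{s+1}K_s^{-3}$. So every point of $B_s$ is $(s+1,\alpha_{s+1})$-isolated, and Lemma 10 applies to $f_{s+1}$ there. The identity $\langle u_{s+1},Tu_s\rangle=\langle Tu_{s+1},u_s\rangle$ and (10) give
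$$|f_{s+1}-f_s|\le K_s^C\varepsilon_s\qquad\text{on }B_s.$$
Interpolating with the bound on third derivatives, we get
$$\|f_{s+1}-f_s\|_{C^2(B_s)}\le K_s^C\varepsilon_s^{1/3}\le t_{s+1}^2.$$
Thus the gradient and Hessian bounds hold for $f_{s+1}$ on $B_s$, with constant $\alpha_{s+1}$. In particular, $f_{s+1}$ has a zero $z$ within $t_{s+1}^2$ of $k_s$, and $z$ is a $t_{s+1}$-centre.

Choose $k_{s+1}\in\Gamma_z$ by Lemma 11. By property (c), it is $(s+2,\alpha_{s+1})$-isolated. Also $B_{s+1}\subset B_s$. This completes the induction.

We now have finitely supported vectors $u_s$ with $\|u_s\|\ge1$ and $\|(H(k_s)-E)u_s\|\le\varepsilon_s\to0$. For the same vector $u_s$, the bound $2\varepsilon_s$ holds on an open set of $k$. Hence $E$ belongs to the spectrum of $\int^\oplus H(k)\,dk$, and so to that of $\int^\oplus\mathbf H_\theta\,d\theta$.

Translation in $x$ replaces $\theta$ by $\theta+\omega^{\mathsf T}x$. These orbits are dense, since $\omega n\ne0$ for $n\ne0$. By norm continuity, $\operatorname{spec}\mathbf H_\theta$ is independent of $\theta$. Therefore
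$$I\subset\operatorname{spec}\mathbf H_\theta\qquad\text{for every }\theta.\tag{12}$$

## 10. Proofs of the theorems

*Theorem A.* Fix $\Omega$ and $\kappa$, and use the high-energy data with $\rho=2^j$ for all large $j$. For each $j$ we remove from $\mathrm{DC}_\kappa$ a set of measure at most $6\rho^{-l-3}$. By Borel–Cantelli, almost every $\omega\in\mathrm{DC}_\kappa$ is removed only finitely often. The intervals $I'=(\rho^2+1,16\rho^2-1)$ cover a half-line. Statement 1 follows from (12), statement 3 from Propositions 7 and 8, and statements 2 and 4 from Proposition 9. Take a countable union over $\kappa$ and $\Omega$. ∎

*Theorem B.* All thresholds above are uniform for the potentials $\lambda v$ with $|\lambda|\le1$. Choose $\kappa$ with $|\Omega\setminus\mathrm{DC}_\kappa|<\varepsilon/3$. Choose a large dyadic $\rho_0$ so that the sets removed for $\rho\ge\rho_0$ have total measure less than $\varepsilon/3$.

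On $I=[-2,16\rho_0^2]$ use the small-coupling data, with $X$ large and $6/X<\varepsilon/3$. They are available when $|\lambda|\|v\|_1\le1/(4K_2)$. The resulting intervals $I'$ cover $(-1,\infty)$, which contains the whole spectrum. Apply Propositions 7–9. ∎
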